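\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\ms}{\mathcal S}
\newcommand{\mf}{\mathcal F}
\newcommand{\mg}{\mathcal G}
\newcommand{\mh}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
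\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Operators in asymptotic $\ell_p$ spaces]{Operators in asymptotic $\ell_p$ spaces and a weak Hilbert space with the scalar-plus-compact property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen a criterion of Pelczar-Barwacz for the existence of strictly singular non-compact operators on subspaces, and remove the unconditionality assumption from its application to asymptotic $\ell_p$ spaces. In the opposite direction, for every $1<p<\infty$ we construct a superreflexive asymptotic $\ell_p$ space, real or complex, in which every operator from a subspace to a quotient is a compact perturbation of a multiple of the canonical map. For $p=2$ the space can be taken to be a weak Hilbert space.
\end{abstract}

\maketitle

\section*{Introduction}

A Banach space has the \emph{scalar-plus-compact property} if each operator on it is a multiple of the identity plus a compact operator. The hereditarily indecomposable (HI) space of W.T.~Gowers and B.~Maurey \cite{GM} has this property with ``strictly singular'' in place of ``compact''. Gowers \cite{G} found a strictly singular non-compact operator from one of its subspaces into the space, and suggested that non-trivial operators of this kind, defined on subspaces, might exist in all reflexive spaces. They exist also in the space of S.A.~Argyros and R.~Haydon \cite{AH}, the first one with the scalar-plus-compact property.

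Sufficient conditions for the existence of such operators were given in \cite{AOST,S2,AS}. A.~Pelczar-Barwacz \cite[Th.~4.2]{PB} proved a higher order criterion for spaces with an $\ms_\alpha$-unconditional basis. She deduced \cite[Cor.~4.4]{PB} that an asymptotic $\ell_p$ space $X$ with an $\ms_\omega$-unconditional basis admits a strictly singular non-compact operator from a subspace into $X$, provided some normalized basic sequence in $X$ is $\omega$-strongly dominated by the basis of an associated Tsirelson-type space.

Recently P.~Wang and Z.~Zhu \cite{WZ} showed that some hypothesis is needed in general. They constructed a real reflexive space in which every operator from a subspace into the space is a multiple of the inclusion plus a compact operator. Their theorem asserts neither superreflexivity nor an asymptotic $\ell_p$ structure, and over $\mathbb C$ it concerns only operators on the whole space.

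We go further in both directions. First we weaken the assumptions of the criterion of \cite{PB} and obtain an operator that maps a subspace into itself (Th.~\ref{criterion}). In asymptotic $\ell_p$ spaces, $1\le p<\infty$, no unconditionality is then required (Cor.~\ref{cor-as}).

Our main result (Th.~\ref{main}) shows that the remaining hypothesis cannot be dropped, even if one asks only for an operator that is not scalar-plus-compact, and even very close to Hilbert space. \emph{For each $1<p<\infty$ and either scalar field there is a superreflexive asymptotic $\ell_p$ space $X_p$ such that, for all closed subspaces $Y,Z\subset X_p$, every operator $Y\to X_p/Z$ is a multiple of the canonical map plus a compact operator.} Thus all subspaces of quotients of $X_p$ and of $X_p^*$ have the scalar-plus-compact property. For $p=2$ we obtain weak Hilbert spaces of this kind, in which the distance of $n$-dimensional subspaces to $\ell_2^n$ grows as slowly as we please (Cor.~\ref{weakH}). Uniformly convex HI spaces and quotient HI spaces are due to V.~Ferenczi \cite{F1,F2}, and a weak Hilbert space with an unconditional basis and few symmetries is given in \cite{ABR}. To our knowledge, neither a superreflexive space with the scalar-plus-compact property nor an HI weak Hilbert space was known.

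As in \cite{WZ}, we use the coding of \cite{MR,GM} with the almost orthogonal subsets of $\ell_2$ of E.~Odell and Th.~Schlumprecht \cite{OS} in place of weights, and choose one set of coefficients for vectors and functionals simultaneously. The main new ingredient is a norming set of vector-valued polynomials in which sums are allowed to overlap and cancel. This forces the local structure of the space. The cancellations are controlled by a linearization lemma and by a version of the Odell--Schlumprecht sets in which whole coded chains are almost orthogonal.

Section 1 fixes notation. Section 2 contains a Tsirelson-type estimate, which is used in Section 3 to construct operators. Section 4 is devoted to almost orthogonal chains and Section 5 to the spaces $X_p$. The last two sections do not depend on Sections 2 and 3.

\section{Preliminaries}

The scalar field $\K$ is $\mathbb R$ or $\mathbb C$. Subspaces are closed and operators are bounded. For a vector $x$ in a space with a basis, $\ran x$ is the smallest interval containing $\supp x$, and $Ex$ is the restriction of $x$ to $E\subset\N$. We write $x<y$ if $\max\supp x<\min\supp y$, and $n\le x$ if $n\le\min\supp x$. The space is \emph{asymptotic $\ell_p$} if normalized sequences $n\le x_1<\dots<x_n$ are uniformly equivalent to the unit vector basis of $\ell_p^n$.

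A family of finite subsets of $\N$ is \emph{regular} if it is hereditary, spreading and compact in $2^\N$. The Schreier families $\ms_\alpha$, $\alpha<\omega_1$, are regular (see \cite[Section 1]{PB}). Here $\ms_0$ consists of the sets with at most one element, and $\ms_{\alpha+1}$ of the unions of sets $m\le F_1<\dots<F_m$ from $\ms_\alpha$. Successive sets are \emph{$\ms_\alpha$-admissible} if their minima form a set in $\ms_\alpha$. We use two standard facts.
\begin{enumerate}
\item[(S1)] For finite $k$, a union of at most $m$ members of $\ms_k$ contained in $[m,\infty)$ belongs to $\ms_{k+1}$, whether or not they are successive \cite{ADKM}.
\item[(S2)] Let $\alpha$ be a limit ordinal. Call a regular family \emph{$\alpha$-small} if its Cantor--Bendixson index is less than $\omega^\alpha$. If $\mf,\mg$ are $\alpha$-small, so is $\{F\cup G:F\in\mf,G\in\mg\}$. If $\mg$ is $\alpha$-small, there are $\beta<\alpha$ and $j_1<j_2<\dots$ with $\{j_i:i\in G\}\in\ms_\beta$ for all $G\in\mg$ (see \cite{Ga,OTW}).
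\end{enumerate}
We also need the repeated averages of \cite{AMT}, in the following form.

\begin{fact}\label{averages}
Let $(\nu_j)\subset\N$ satisfy $\nu_{j+1}\ge4\nu_j$, and let $d\ge0$. There is a probability vector $(\mu_j)_{j\le l}$ such that $\{\nu_1,\dots,\nu_l\}\in\ms_{d+1}$ and $\sum_{\nu_j\in G}\mu_j\le2/\nu_1$ for all $G\in\ms_d$.
\end{fact}

\begin{proof}
We regard $\mu$ as a measure on $\{\nu_j\}$. For $d=0$ take the uniform measure on the first $\nu_1$ points. For $d>0$ average $\nu_1$ consecutive measures given by the case $d-1$. Let $G\in\ms_d$, and let $m$ be the last point in the support of the first of these measures that charges $G$. Then $G$ is a union of at most $m$ members of $\ms_{d-1}$. So the later measures give it total mass at most $m\sum_{i\ge1}2/(4^im)<1$.
\end{proof}

For $0<\theta\le1$ and $1\le p<\infty$ the space $T_\theta^{(p)}$ is the completion of $c_{00}$ under the smallest norm such that $\|a\|\ge\|a\|_\infty$ and $\|a\|^p\ge\theta\sum_k\|E_ka\|^p$ for all $\ms_1$-admissible $(E_k)$. Thus $\|a\|^p$ is the supremum of the sums $\sum_i\theta^{l_i}|a_i|^p$ over the terminal nodes $\{i\}$ of an $\ms_1$-admissible tree, $l_i$ being the depth of $\{i\}$. Up to an equivalent norm $T_1^{(p)}=\ell_p$.

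\section{Lower Tsirelson-type estimate with gaps}

The following notion will replace partial unconditionality.

\begin{definition}
Let $(w_i)$ be a normalized block sequence in $X$ and $(e_i)$ a basic sequence. We say that $(w_i)$ \emph{$C$-dominates $(e_i)$ on $\mf$ with gaps} if $\|\sum_{i\in F}a_ie_i\|\le C\|x\|$ whenever $F\in\mf$ and $x\in X$ satisfies $(\ran w_i)x=a_iw_i$ for all $i\in F$.
\end{definition}

Let $X$ be asymptotic $\ell_p$, $1\le p<\infty$. Its \emph{lower asymptotic constant} $\theta_n$ is the largest number such that $\|\sum x_k\|^p\ge\theta_n\sum\|x_k\|^p$ for all $n\le x_1<\dots<x_l$ with $\ms_n$-admissible supports. The limit $\theta=\lim\theta_n^{1/n}\in(0,1]$ is the constant considered in \cite[Section 2]{PB}. We prove a version with gaps of \cite[Th.~2.2]{PB}, using a renorming of the type found in \cite{OTW}.

\begin{theorem}\label{gaps}
There is $C$ such that for every $M\in\N$ some normalized block sequence in $X$ $C$-dominates the unit vector basis of $T_\theta^{(p)}$ on $\ms_M$ with gaps.
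\end{theorem}

\begin{proof}
Renorming does not change $\theta$, so we assume the basis is bimonotone. Let $\tau=2^{-1/M}\theta$ and fix $n$ with $\theta_n\ge\tau^n$. Let $N_j(x)$ be the supremum of $\sum_k\|E_kx\|^p$ over $\ms_j$-admissible intervals. Extending each interval up to the next one shows that $\tau^nN_n(x)\le\|x\|^p=N_0(x)$ for $x\ge n$. Hence
$$\tn{x}^p=\sum_{j=0}^{n-1}\tau^jN_j(x)$$
defines an equivalent bimonotone norm on these vectors. For $\ms_1$-admissible intervals $(E_k)$ we have
\begin{equation}\label{onestep}
\tau\sum_k\tn{E_kx}^p\le\sum_{j=0}^{n-1}\tau^{j+1}N_{j+1}(x)\le\tn{x}^p.
\end{equation}
Put $\rho=\lim_k\sup\{\tn{x}:\|x\|=1,\ x\ge k\}$. Choose $k\ge n$ with $\tn x\le2\rho\|x\|$ for $x\ge k$, and a normalized block sequence $k\le w_1<w_2<\dots$ with $\tn{w_i}\ge\rho/2$.

Let $F\in\ms_M$, let $(\ran w_i)x=a_iw_i$ for $i\in F$, and put $a=\sum_{i\in F}a_ie_i$. Iterating \eqref{onestep} along a tree gives
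$$2\rho\|x\|\ge\tn{[k,\infty)x}\ge\tfrac\rho2\|a\|_{T_\tau^{(p)}}.$$
In a sum $\sum\theta^{l_i}|a_i|^p$ associated with a tree, the terms with $l_i\le M$ contribute at most $2\|a\|^p_{T_\tau^{(p)}}$. The others contribute at most $2\tau^M\sum_{i\in F}|a_i|^p\le2\|a\|^p_{T_\tau^{(p)}}$, since $F\in\ms_M$. Therefore $\|a\|_{T_\theta^{(p)}}\le16\|x\|$.
\end{proof}

\section{Strictly singular non-compact operators}

Fix a limit ordinal $\alpha<\omega_1$. As in \cite[Th.~4.2]{PB}, let $E$ be a space not containing $c_0^n$'s uniformly, with a normalized unconditional basis $(e_i)$ dominated by all its subsequences. The domination holds with a uniform constant $D$ (see the proof of that theorem), and we may assume that $(e_i)$ is 1-unconditional.

A normalized basic sequence $(x_i)$ is \emph{$\alpha$-strongly dominated} by $(e_i)$ if there are increasing $\alpha$-small families $\mf_n$, with indices tending to $\omega^\alpha$, such that
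$$\Delta_n=\sup\Big\{\Big\|\sum a_ix_i\Big\|:\ a\in c_{00},\ \|a\|_E\le1,\ \max_{F\in\mf_n}\|Fa\|_E\le2^{-n}\Big\}\longrightarrow0.$$
The next lemma is a variant of \cite[Lemma 3.6]{PB}, which goes back to \cite{S2}.

\begin{lemma}\label{strong}
In this situation there are increasing $\alpha$-small families $\mg_n\supset\ms_0$, integers $l_n$, numbers $\delta_n\to0$ and a constant $C_0$ such that the norms $|a|_n=\max_{F\in\mg_n}\|Fa\|_E$ satisfy:
\begin{enumerate}
\item $\|\sum a_ix_i\|\le C_0\sup_n4^{-n}|a|_n$ for $a\in c_{00}$;
\item if $m<n$ and $a$ is a sum of $l_n$ disjointly supported vectors $b$ with $|b|_m>\delta_n$, then $|a|_n>4^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k_n\nearrow\infty$ with $\Delta_{k_n}\le8^{-n-1}$ and put $\delta_n=2^{-k_n}$. As $E$ has finite cotype, there is $l_n$ such that any sum of $l_n$ disjointly supported vectors of norm greater than $\delta_n$ has norm greater than $4^n$. Let $\mg_0=\ms_0$ and $\mh_n=\mf_{k_n}\cup\mg_{n-1}$, and let $\mg_n$ consist of the unions of at most $l_n$ members of $\mh_n$. Then (2) holds.

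Suppose $|a|_n\le4^n$ for all $n$. Inductively, let $F_n$ be the union of a maximal disjoint family of sets $G\in\mh_n$ with $G\subset\supp a\setminus\bigcup_{m<n}F_m$ and $\|Ga\|_E>\delta_n$. This family has fewer than $l_n$ members, since otherwise $|a|_n>4^n$. So $F_n\in\mg_n$ and $\|F_na\|_E\le4^n$. The sets $F_n$ partition $\supp a$. For $n\ge2$, maximality at the previous step gives $\|\sum_{F_n}a_ix_i\|\le4^n\Delta_{k_{n-1}}\le2^{-n}$. By scaling, $\|\sum_{F_1}a_ix_i\|\le4\Delta_{k_1}/\delta_1$. This proves (1).
\end{proof}

\begin{theorem}\label{criterion}
Let $X$ be a Banach space with a basis and let $E$ be as above. Assume that
\begin{enumerate}
\item some normalized basic sequence $(x_i)\subset X$ is $\alpha$-strongly dominated by $(e_i)$;
\item there is $C$ such that for each $\beta<\alpha$ some normalized block sequence $C$-dominates $(e_i)$ on $\ms_\beta$ with gaps.
\end{enumerate}
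Then there are a block subspace $Y\subset X$ and a strictly singular non-compact operator $T:Y\to Y$.
\end{theorem}

\begin{remark}
In \cite[Th.~4.2]{PB} the basis is $\ms_\alpha$-unconditional, and the blocks in (2) dominate $(e_i)$ on $\ms_\beta$ in the ordinary sense and have supports in some $\ms_{r_\beta}$, $r_\beta\in\N$. After passing to subsequences the relevant unions of supports lie in $\ms_\alpha$, see \cite[(4.1)]{PB}. Projecting onto them gives our condition (2). So Theorem~\ref{criterion} contains that result.
\end{remark}

\begin{proof}[Proof of Theorem \ref{criterion}]
We use the notation of Lemma~\ref{strong}. By Pt\'ak's lemma, every infinite set carries finitely supported probability vectors with arbitrarily small mass on all members of a given $\mg_n$. By Lemma~\ref{strong}(1), every subsequence of $(x_i)$ therefore has convex combinations of arbitrarily small norm. So $(x_i)$ is weakly null.

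By (2) and (S2), for each $n$ there is a normalized block sequence $(w_i^n)_i$ all of whose subsequences $CD$-dominate $(e_i)$ on $\mg_n$ with gaps. Passing to subsequences of these, we find by a gliding hump argument an infinite $M\subset\N$ and a block sequence $(x_i')_{i\in M}$, equivalent to $(x_i)_{i\in M}$, such that the groups $x_i'<w_i^1<\dots<w_i^i$, $i\in M$, are successive. Following \cite{AOST,PB} put $y_i=\sum_{n\le i}2^{-n}w_i^n$. Let $Y=[x_i',y_i:i\in M]$.

Consider a finite sum $w=\sum_{i\in M}(a_iy_i+b_ix_i')$. Domination with gaps by $(w_i^1)$ gives $|a_i|\le2CD\|w\|$. Using this for $i<n$, and $(w_i^n)$ for $i\ge n$, we get
\begin{equation}\label{growth}
|a|_n\le2^{n+1}CD\|w\|,\qquad n\in\N.
\end{equation}
Set $Tw=\sum a_ix_i'$. By Lemma~\ref{strong}(1) and \eqref{growth} there is $C_1$ with
$$\|Tw\|\le C_1\max\{|a|_m,2^{-m}\|w\|\}\qquad\text{for all }m.$$
So $T$ extends to an operator on $Y$. It is not compact, as $Ty_i=x_i'$.

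Suppose $T$ is bounded below on an infinite dimensional subspace $W$. Then $\|w\|$ is equivalent to $|a|_m$ on $W$ for some $m$. Consider the functionals in $B_{E^*}$ with support in $\mg_m$ whose $i$-th coordinate has real and imaginary parts in $4^{-i}\Z$, for each $i$. They form a countable weak$^*$ compact set which norms $|\cdot|_m$ up to a constant. So $W$ embeds in the space of continuous functions on a countable compact set, and hence contains $c_0$ \cite{PS}.

After a perturbation we obtain successive blocks of the basis of $Y$, with bounded partial sums, whose coefficient vectors $a$ satisfy $|a|_m>\delta$ for a fixed $\delta>0$. For large $n$ the sum of $l_n$ of them has $|a|_n>4^n$, by Lemma~\ref{strong}(2). This contradicts \eqref{growth}.
\end{proof}

Taking $E=T_\theta^{(p)}$, as in \cite{PB}, and using Theorem~\ref{gaps}, we obtain \cite[Cor.~4.4]{PB} without its unconditionality assumption.

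\begin{corollary}\label{cor-as}
Let $X$ be an asymptotic $\ell_p$ space, $1\le p<\infty$, and let $\theta=\lim\theta_n^{1/n}$. If a normalized basic sequence in $X$ is $\omega$-strongly dominated by the unit vector basis of $T_\theta^{(p)}$, then some subspace $Y\subset X$ admits a strictly singular non-compact operator $Y\to Y$.
\end{corollary}

\section{Almost orthogonal chains in $\ell_2$}

Let $\U$ be the set of non-negative finitely supported unit vectors of $\ell_2$. Products and powers of vectors are taken coordinatewise. In this section $f(k)=\log_2(k+1)$, and $\|\cdot\|$ is the 1-unconditional norm of Schlumprecht's space $S$ \cite{S1}. It satisfies
$$\|u\|=\max\Big\{\|u\|_\infty,\ \sup_{k\ge2}\frac{\|u\|_{(k)}}{f(k)}\Big\},\qquad\|u\|_{(k)}=\sup_{E_1<\dots<E_k}\sum_{l=1}^k\|E_lu\|,$$
where the $E_l$ are intervals.

Let $C_n$ be the set of those $\chi\in\U$ for which there are $u,u^*\ge0$, supported in $\supp\chi$, with
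$$\|u\|_{(2^n)}\le2,\qquad\|u^*\|_{S^*}\le1,\qquad\|\chi-\sqrt{uu^*}\|_2\le2^{-n}.$$
These sets decrease with $n$. A sequence $\chi_1<\chi_2<\dots$ in $C_1$ is \emph{rapid} if $\chi_{j+1}\in C_{\max\supp\chi_j}$ for all $j$. Subsequences of rapid sequences are rapid. Put
$$D_m=\Big\{m^{-1/2}\sum_{j=1}^m\chi_j:\ m\le\chi_1<\dots<\chi_m\text{ is rapid}\Big\}.$$
The next two lemmas are versions of the entropy argument of \cite{OS} and of the estimates in \cite{S1}; compare also \cite[Sections 2, 3]{WZ}. We prove them in the form we need.

\begin{lemma}\label{entropy}
For each $n$ there is $N$ such that for any $\chi_1<\dots<\chi_N$ in $\U$ we have $|G|^{-1/2}\sum_{i\in G}\chi_i\in C_n$ for some non-empty $G\subset\{1,\dots,N\}$.
\end{lemma}

\begin{proof}
For a finitely supported probability vector $h$ let $H(h)$ be the maximum of $\sum_{i\in\supp h}h(i)\log u(i)$ over $0\le u\in B_S$. Let $u_h$ be a maximizer with the same support as $h$. Differentiating along segments from $u_h$ gives $\sum hu/u_h\le1$ for $0\le u\in B_S$. So $u_h^*=h/u_h\in B_{S^*}$.

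If $h$ is the average of probability vectors $h_1<\dots<h_L$, define the \emph{defect} of this average as
$$\delta=H(h)-\frac1L\sum_lH(h_l)+\log L.$$
The norms of the restrictions of $u_h$ to the sets $\supp h_l$ have sum at most $f(L)$. By concavity of the logarithm, $\delta\le\log f(L)$.

Let $L=2^n$ and $N=L^r$, where $r^{-1}\log f(L^r)\le4^{-n}$. Form the average of $\chi_1^2,\dots,\chi_N^2$ in $r$ stages, averaging $L$ consecutive vectors at a time. The mean defects of the stages add up to the defect of the whole average of $N$ vectors. So one of the intermediate averages $h=L^{-1}\sum h_l$ has defect $\delta\le4^{-n}$.

Put $u=L^{-1}\sum u_{h_l}$. Then $\|u\|\le1$. Also $\|u\|_{(L)}\le2$, since $L$ intervals cut $L$ successive vectors into at most $2L$ pieces. With $t=u/u_h$ we have $\sum ht\le1$ and $\sum h\log t=-\delta$. Hence
$$\|\sqrt h-\sqrt{uu_h^*}\|_2^2=\sum h(1-\sqrt t)^2\le\sum h(t-1-\log t)\le4^{-n}.$$
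So $\sqrt h\in C_n$, and $\sqrt h$ has the required form.
\end{proof}

\begin{lemma}\label{orth}
The numbers $\e(m)=\sup\{\la\varphi,\chi\ra:\varphi\in D_m,\chi\in C_m\}$ tend to $0$. Moreover, for $\varphi\in D_m$ and $\varphi'\in D_{m'}$,
\begin{equation}\label{pair}
\la\varphi,\varphi'\ra\le m^{-1/2}+m^{1/2}\e(m').
\end{equation}
\end{lemma}

\begin{proof}
Let $A(m)$ be the supremum of $\|u_1+\dots+u_m\|$ over $u_1<\dots<u_m$ such that $\|u_j\|\le2$ and $\|u_{j+1}\|_{(k)}\le2$ for $k\le2^{\max\supp u_j}$. We first show that $\gamma=\limsup A(m)/m$ is zero. Fix $\eta>0$ and $k_0$, and choose $B$ with $A(l)\le(\gamma+\eta)l+B$ for all $l$. Let $U=\sum u_j$ be as above.

For $2\le k\le k_0$ we have $\|U\|_{(k)}\le(\gamma+\eta)m+k_0(B+4)$, because an interval cuts at most two of the $u_j$. For $k>k_0$ let $j_0$ be the first $j$ with $2^{\max\supp u_j}\ge k$, or $m$ if there is none. The sum of the earlier vectors has $\ell_1$-norm at most $2\log_2k$. Also $\|u_{j_0}\|_{(k)}\le2f(k)$, and $\|u_j\|_{(k)}\le2$ for $j>j_0$. Thus $\|U\|_{(k)}/f(k)\le4+2m/f(k_0)$. It follows that $\gamma\le\max\{(\gamma+\eta)/f(2),2/f(k_0)\}$. As $f(2)>1$, we get $\gamma=0$.

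Now let $\varphi=m^{-1/2}\sum\chi_j\in D_m$ and $\chi\in C_m$, with associated pairs $(u_j,u_j^*)$ and $(u,u^*)$. By the Cauchy--Schwarz inequality,
$$\Big\la\sum_j\sqrt{u_ju_j^*},\sqrt{uu^*}\Big\ra^2\le\Big\la\sum_ju_j,u^*\Big\ra\Big\la u,\sum_ju_j^*\Big\ra\le2A(m).$$
Adding the approximation errors gives $\e(m)\le(2A(m)/m)^{1/2}+4m^{-1/2}+2^{-m}$, which tends to $0$.

For \eqref{pair}, note that the first $\chi_j$ whose support meets $\supp\varphi'$ has $\max\supp\chi_j\ge m'$. So all later ones belong to $C_{m'}$.
\end{proof}

Let $\prec$ be a strict partial order on $\N$ such that $r\prec r'$ implies $r<r'$, the predecessors of each element form a chain, and there are no infinite chains. Given sets $B_r\subset\U$, $r\in\N$, a \emph{chain vector} is a finite sum $\sum_s\gamma_s\varphi_s$, where
$$\gamma_s\ge0,\quad\sum\gamma_s^2\le1,\quad\varphi_1<\varphi_2<\dots,\quad\varphi_s\in B_{r_s},\quad r_1\prec r_2\prec\dots.$$
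The numbers $r_s$ are its \emph{labels}.

\begin{proposition}\label{labels}
The sets $B_r$ can be chosen so that the following hold.
\begin{enumerate}
\item If $\Phi,\Psi$ are chain vectors with no common label, and all their labels exceed $m$, then $\la\Phi,\Psi\ra\le2^{1-m}$.
\item For every $r$ and every infinite block sequence $(\chi_n)\subset\U$ there are finite sets $G_1<\dots<G_m$ such that $\chi_n$ is supported in $[\max\{m,|G_j|\},\infty)$ for $n\in G_j$, and
$$\sum_{j=1}^m\sum_{n\in G_j}(m|G_j|)^{-1/2}\chi_n\in B_r.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $m_1<m_2<\dots$ such that
\begin{equation}\label{lac}
m_r^{-1/2}+m_r^{1/2}\sum_{r'>r}\e(m_{r'})\le2^{-r-1},\qquad r\in\N.
\end{equation}
Let $B_r$ consist of those $\varphi\in D_{m_r}$ for which $\la\varphi,\Phi\ra\le2^{-r}$ whenever $\Phi$ is a chain vector with labels greater than $r$ and with terms supported in $[1,\max\supp\varphi]$. This is a legitimate definition. Indeed, for vectors supported in a fixed interval $[1,N]$ only labels with $m_r\le N$ occur, and membership is decided by downward induction on $r$.

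An arbitrary chain vector has at most one term that straddles $\max\supp\varphi$. By \eqref{pair} and \eqref{lac}, we thus have $\la\varphi,\Phi\ra\le2^{1-r}$ for $\varphi\in B_r$ and all chain vectors $\Phi$ with labels greater than $r$. To get (1), pair each term of $\Phi$ or $\Psi$ with the part of the other vector that has larger labels. The total is at most $\sum_{r>m}2^{1-r}$.

We prove (2) with $m=m_r$. By Lemma~\ref{entropy} there is an infinite rapid sequence of vectors $\psi_j=|G_j|^{-1/2}\sum_{n\in G_j}\chi_n$ satisfying the support condition. For $j\ge2$ put
$$W_j=\{r'>r:\ \max\supp\psi_{j-1}<m_{r'}\le\max\supp\psi_j\}.$$
These sets are finite and successive. Let $\eta=2^{-r-1}$. Say that a chain $\mathcal C\subset\N$ \emph{hits} $j$ if $\la\Phi,\psi_j\ra>\eta$ for some chain vector $\Phi$ with labels in $\mathcal C\cap W_j$.

We claim that there is an infinite set $J$ no two elements of which are hit by the same chain. Otherwise Ramsey's theorem gives an infinite $J$ in which every pair $j<j'$ is hit by a chain $\mathcal C_{j,j'}$. We may take these chains closed under predecessors. Let $\Phi_{j,j'}$ witness that $\mathcal C_{j,j'}$ hits $j'$.

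Fix an integer $N>2\eta^{-2}$ and a large $j'\in J$. No $N$ of the vectors $\Phi_{j,j'}$ have pairwise disjoint sets of labels. Indeed, by (1) their sum would have norm at most $\sqrt{2N}$, while its inner product with $\psi_{j'}$ exceeds $N\eta$. Take a maximal family of these vectors with disjoint sets of labels. Every $\Phi_{j,j'}$ shares a label $r'\in W_{j'}$ with some member $\Phi_{i,j'}$ of the family. The elements of $\mathcal C_{j,j'}\cap W_j$ are predecessors of $r'$, so $\mathcal C_{i,j'}$ hits $j$.

Thus $N$ chains suffice to hit all $j\in J$ below $j'$. The set of chains is closed in $2^\N$, and hitting $j$ depends only on the finite set $W_j$. Letting $j'\to\infty$ we find by compactness $N$ chains which together hit all of $J$. One of them is infinite, a contradiction. This proves the claim.

Take $F\subset J$ with $|F|=m$, and put $\varphi=m^{-1/2}\sum_{j\in F}\psi_j\in D_m$. Let $\Phi$ be a chain vector with labels greater than $r$, and let $\Phi_j$ be its part with labels in $W_j$. A term with label $r'\notin W_j$ has inner product at most $\e(m_{r'})$ with $\psi_j$, since either it is supported after $\psi_j$ or $\psi_j\in C_{m_{r'}}$. By homogeneity, $\la\Phi_j,\psi_j\ra\le\eta\|\Phi_j\|_2$ for all $j\in F$ with at most one exception. Since $\sum_j\|\Phi_j\|_2^2\le1$,
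$$\la\Phi,\varphi\ra\le m^{-1/2}+\eta+m^{1/2}\sum_{r'>r}\e(m_{r'})\le2^{-r}.$$
So $\varphi\in B_r$.
\end{proof}

\section{Asymptotic $\ell_p$ spaces with very few operators}

Fix $1<p<\infty$ and let $1/p+1/q=1$. Let $\F$ be $\mathbb Q$ or $\mathbb Q+i\mathbb Q$, according to the scalar field.

We work with arrays indexed by $\N\times\Z$. We write them as $a=\sum_ka^{(k)}z^k$, so that multiplication by $z$ shifts the second index. The bilinear pairing of $\ell_q(\N\times\Z)$ with $\ell_p(\N\times\Z)$ satisfies $\la za,z\xi\ra=\la a,\xi\ra$. Supports and restrictions $Ea$ refer to the first index only. The \emph{profiles} of $a\in\ell_q(\N\times\Z)$ and $\xi\in\ell_p(\N\times\Z)$ are the sequences $|a|(i)=\|a(i,\cdot)\|_q$ and $|\xi|(i)=\|\xi(i,\cdot)\|_p$. Thus $|\la a,z^k\xi\ra|\le\la|a|,|\xi|\ra$ for all $k$.

A \emph{polynomial} is an array with finitely many non-zero entries, all having $k\ge0$. It acts on $x\in c_{00}$ by evaluation at $z=1/2$:
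$$a(x)=\sum_{k\ge0}2^{-k}\la a^{(k)},x\ra.$$
In particular $(za)(x)=a(x)/2$.

A \emph{history} is a sequence $h=(\nu_0,a_1,\nu_1,\dots,a_l,\nu_l)$, $l\ge0$, where $\nu_0<\dots<\nu_l$ are positive integers and $a_s$ is a polynomial over $\F$ supported in $(\nu_{s-1},\nu_s]$. Its initial segment ending with $\nu_s$ is denoted by $h_s$. The history is \emph{admissible} if $\{\nu_1,\dots,\nu_l\}\in\ms_{\nu_0}$.

Fix an injection $\sigma$ from the countable set of histories into $\N$ such that $\sigma(h)>\nu_l$ and $\sigma(h)>\sigma(h_s)$ for $s<l$. Put $\sigma(h')\prec\sigma(h)$ if $h$ is admissible and $h'$ is a proper initial segment of $h$. This order has no infinite chains, as the Schreier families are compact. Let $(B_r)$ be given by Proposition~\ref{labels}.

We call $\sigma(h_{s-1})$ the \emph{label} of the term $a_s$. An admissible history is \emph{special} if for each $s$ there is $\varphi_s\in B_{\sigma(h_{s-1})}$, supported in $(\nu_{s-1},\nu_s]$, with $|a_s|\le\varphi_s^{2/q}$.

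\begin{definition}
Let $K$ be the smallest set of polynomials such that:
\begin{enumerate}
\item[(K1)] the constant polynomial $te_i$ is in $K$ for $i\in\N$ and $t\in\F$, $|t|\le1$;
\item[(K2)] if $a_1,\dots,a_N\in K$ are supported in $[N,\infty)$ and $\|\sum a_j\|_q\le1$, then $z\sum a_j\in K$;
\item[(K3)] if $a_1,\dots,a_l\in K$ are the terms of a special history, $\gamma\in\F^l$, $\|\gamma\|_q\le1$, and $E$ is an interval, then $zE\sum\gamma_sa_s\in K$.
\end{enumerate}
The space $X_p$ is the completion of $c_{00}$ under $\|x\|=\sup_{a\in K}|a(x)|$.
\end{definition}

The supports in (K2) may overlap. By induction, $K$ lies in the unit ball of $\ell_q(\N\times\Z)$. It is stable under restriction to intervals, and under multiplication by $z$ and by scalars from $\F$ of modulus at most one. Hence $\|x\|_\infty\le\|x\|\le2\|x\|_p$, and $(e_i)$ is a bimonotone basis. We write $\|\cdot\|_*$ for the norm of $X_p^*$, also for functionals given by polynomials, and $K_I$ for the set of elements of $K$ supported in $I$.

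By (K2), scaling and approximation, for $a_1,\dots,a_N\in K$, $t\in\K^N$ and $x\ge N$ we have
\begin{equation}\label{basic}
\Big|\sum_jt_ja_j(x)\Big|\le2\max\Big\{\Big\|\sum_jt_ja_j\Big\|_q,\|t\|_\infty\Big\}\|x\|.
\end{equation}

\begin{proposition}\label{geometry}
The space $X_p$ is asymptotic $\ell_p$ and superreflexive. If $V\subset[e_i:i\ge81^n]$ and $\dim V\le n$, then $V$ is $8$-isomorphic to a subspace of a quotient of $\ell_p$. For $p=2$ such a $V$ is also $8$-complemented in $X_2$.
\end{proposition}

\begin{proof}
By \eqref{basic}, $\|\sum x_j\|\ge\frac12(\sum\|x_j\|^p)^{1/p}$ for $N\le x_1<\dots<x_N$. Now let $(x_j)$ be any block sequence, $E_j=\ran x_j$ and $a\in K$. Applying \eqref{basic} to the average of $j$ copies of $E_ja$ gives $|a(x_j)|\le2\max\{\|E_ja\|_q,1/j\}\|x_j\|$. As $(1/j)\in\ell_q$, H\"older's inequality yields an upper $\ell_p$-estimate.

Let $V$ be as stated and $N=81^n$. Using a $\frac14$-net in the sphere of $V$, choose $a_1,\dots,a_N\in K_{[N,\infty)}$ with $\max_j|a_j(x)|\ge\|x\|/2$ on $V$. Let $L$ be $\K^N$ with the norm $(\|\sum t_ja_j\|_q^q+\|t\|_q^q)^{1/q}$. Then $L^*$ is a quotient of $\ell_p$. Define $R:X_p\to L^*$ by $(Rx)(t)=\sum t_ja_j(x)$. By \eqref{basic}, $\|R\|\le2$. The unit vectors of $\K^N$ have norm at most $2$ in $L$, so $\|Rx\|\ge\|x\|/4$ on $V$. If $p=2$ and $P$ is the orthogonal projection onto $R(V)$, then $(R|_V)^{-1}PR$ is a projection onto $V$ of norm at most $8$.

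By James' theorem \cite{J}, a space fails to be superreflexive if and only if for some, equivalently every, $0<\delta<1$ its ball contains arbitrarily long sequences $(x_i)$ with $\operatorname{dist}(\conv(x_i)_{i\le k},\conv(x_i)_{i>k})\ge\delta$ for all $k$. If $X_p$ were not superreflexive, every tail subspace would contain such sequences with $\delta=1/2$. Then quotients of $\ell_p$ would contain them, of every length, with $\delta=1/16$. This is impossible, since the $\ell_p$-sum of these quotients is again a quotient of $\ell_p$.
\end{proof}

We now show that, on $K$, a vector with distant support can be replaced by an $\ell_p$-array of comparable norm. The proof uses Maurey's empirical method.

\begin{lemma}\label{linear}
There are numbers $\e_N\to0$ such that for each finite interval $I\subset[N,\infty)$:
\begin{enumerate}
\item if $x\in B_{X_p}$ is supported in $I$, there is $\xi\in\ell_p(I\times\Z)$ with $\|\xi\|_p\le2$ and $|a(x)-\la a,\xi\ra|\le\e_N$ for all $a\in K$;
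\item if $x^*\in B_{X_p^*}$ is supported in $I$, there is $a\in K_I$ with $\|a-x^*/2\|_*\le3\e_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b\in\conv K_I$. Let $b'$ be the average of $N$ independent, identically distributed random elements of $K_I$ with mean $b$. As $\ell_q$ has non-trivial type, $\mathbb E\|b'-b\|_q\le\delta_N$, where $\delta_N\to0$ depends only on $q$ and $N$. Put $\e_N=2\delta_N+2/N$. By \eqref{basic}, $\|b'\|_*\le2\|b'\|_q+2/N$. Taking expectations gives
\begin{equation}\label{convex}
\|b\|_*\le2\|b\|_q+\e_N,\qquad b\in\conv K_I.
\end{equation}

(1) By \eqref{convex}, for each $b\in\conv K_I$ there is $\xi$ in the ball of radius $2$ of $\ell_p(I\times\Z)$ with $\operatorname{Re}(b(x)-\la b,\xi\ra)\le\e_N$. This expression is affine in each variable and weakly continuous in $\xi$, and the ball is weakly compact. By the minimax theorem one $\xi$ works for all $b$. Stability of $K$ under scalars and under restriction to $I$ gives (1).

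(2) By the bipolar theorem there is $b\in\conv K_I$ with $\|b-x^*\|_*\le\e_N$. Choose a value of $b'$ with $\|b'-b\|_q\le\delta_N$. Applying \eqref{convex} to $(b'-b)/2$ gives $\|b'-b\|_*\le4\e_N$. Take $a=zb'$, which belongs to $K_I$ by (K2).
\end{proof}

\begin{lemma}\label{separate}
Let $d\in\N$ and $c=1/(48(d+1))$. Let $I_1<I_2<\dots$ be finite intervals, and let $y_n\in X_p$ and $y_n^*\in X_p^*$ be supported in $I_n$, with $\|y_n\|=1$, $\|y_n^*\|_*\le1$ and $y_n^*(y_n)\to0$. Then there are $\eta_n\in\ell_p(I_n\times\Z)$ with $\|\eta_n\|_p\le3$, polynomials $f_n\in K_{I_n}$ and numbers $\tau_n\to0$ such that
\begin{enumerate}
\item[(a)] $|\la a,z^k\eta_n\ra|\le\tau_n$ for $a\in K$ and $k<0$;
\item[(b)] $|a(y_n)-\sum_{k\ge0}2^{-k}\la a,z^k\eta_n\ra|\le\tau_n$ for $a\in K$;
\item[(c)] $|\la f_n,z^k\eta_n\ra|\le\tau_n$ for all integers $k<d$;
\item[(d)] $\|f_n-cy_n^*\|_*\le\tau_n$.
\end{enumerate}
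\end{lemma}

\begin{proof}
Below, $o(1)$ refers to $n\to\infty$ and is uniform in $a$ and $k$. Take $\xi_n$ for $y_n$ from Lemma~\ref{linear}(1). Put $\eta_n=(1-z/2)\xi_n$ and $\hat a(k)=\la a,z^k\eta_n\ra$. For $a\in K$ and $k<0$, both $z^{-k}a$ and $z^{-k-1}a$ belong to $K$. So
$$\hat a(k)=\la z^{-k}a,\xi_n\ra-\tfrac12\la z^{-k-1}a,\xi_n\ra=2^ka(y_n)-2^ka(y_n)+o(1).$$
This gives (a). The identity $\sum_{k\ge0}2^{-k}z^k\eta_n=\xi_n$ gives (b).

For $a\in K$ consider the scalar polynomial
$$P_a(z)=\sum_{j=0}^{d-1}\hat a(j)z^j+\Big(\sum_{j\ge d}2^{d-j}\hat a(j)\Big)z^d.$$
Its coefficients have modulus at most $6$, and $P_a(1/2)=a(y_n)+o(1)$ by (b). Choose $g\in K_{I_n}$ with $g(y_n)=1+o(1)$. By Lemma~\ref{linear}(2) choose $h\in K_{I_n}$ with $\|h-y_n^*/2\|_*=o(1)$, so that $h(y_n)=o(1)$. Put
$$b=P_gh-P_hg.$$
As a functional, $b$ equals $P_g(1/2)h-P_h(1/2)g$. Hence $\|b-y_n^*/2\|_*=o(1)$. For $k<d$, property (a) gives
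$$\hat b(k)=\sum_{0\le j\le k}\big(\hat g(j)\hat h(k-j)-\hat h(j)\hat g(k-j)\big)+o(1)=o(1),$$
because the sum vanishes by symmetry.

Finally, $b/(12(d+1))$ is a combination of the $2(d+1)$ elements $z^jg,z^jh$ of $K_{I_n}$, with coefficients of modulus at most $1/(2(d+1))$. Approximate these coefficients within $o(1)$ by elements of $\F$ obeying the same bound, and multiply the result by $z$. For large $n$ this gives $f_n\in K_{I_n}$, by (K2), and (c), (d) hold. For the remaining $n$ take $f_n=0$ and $\tau_n$ large.
\end{proof}

The next proposition is the main estimate.

\begin{proposition}\label{key}
Let $(y_n)\subset X_p$ and $(y_n^*)\subset X_p^*$ be weakly null, with $y_n^*(y_n)\to0$. Then
$$\inf_t\Big\|\sum_nt_n^{1/p}y_n\Big\|\,\Big\|\sum_nt_n^{1/q}y_n^*\Big\|_*=0,$$
where $t$ runs over the finitely supported probability vectors.
\end{proposition}

\begin{proof}
This is clear if $\liminf\|y_n\|=0$. Otherwise, after passing to a subsequence and multiplying by constants, $\|y_n\|\to1$ and $\|y_n^*\|_*\le1$. Fix $d\in\N$. Passing to a further subsequence and making perturbations of total norm at most $2^{-d}$, we may assume that we are in the setting of Lemma~\ref{separate}, with $\sum\tau_n<\infty$. Since $d$ is arbitrary, it suffices to find $t$ with
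\begin{equation}\label{goal}
\Big\|\sum t_n^{1/q}y_n^*\Big\|_*\le\frac{24}c=1152(d+1),\qquad\Big\|\sum t_n^{1/p}y_n\Big\|\le7\cdot2^{-d}.
\end{equation}

\emph{Step 1: blocks with a given label.} Choose $\chi_n\in\U$, supported in $I_n$, with $|f_n|^q+|\eta_n/3|^p\le2\chi_n^2$. Given $r$, apply Proposition~\ref{labels}(2) to a tail of $(\chi_n)$. We obtain a probability vector $(\lambda_n)$, equal to $(m|G_j|)^{-1}$ on $G_j$, with $\psi=\sum\lambda_n^{1/2}\chi_n\in B_r$. Put
$$v=\sum\lambda_n^{1/p}y_n,\quad v^*=\sum\lambda_n^{1/q}y_n^*,\quad H=\sum\lambda_n^{1/p}\eta_n,\quad F=z^2\sum s_nf_n,$$
where the $s_n\in[0,\lambda_n^{1/q}/2]$ are rationals close to $\lambda_n^{1/q}/2$. Applying (K2) within each $G_j$, and then to the $m$ resulting polynomials, shows that $F\in K$. Moreover
\begin{equation}\label{profiles}
|F|\le\psi^{2/q},\qquad|H|\le6\psi^{2/p},\qquad\|H\|_p\le3.
\end{equation}
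If the tail starts far enough and the $s_n$ are close enough, Lemma~\ref{separate} gives, for all $a\in K$,
\begin{gather}
|\la a,z^kH\ra|\le2^{-r}\quad(k<0),\qquad|\la F,z^kH\ra|\le2^{-r}\quad(k<d),\label{vanish}\\
\Big|a(v)-\sum_{k\ge0}2^{-k}\la a,z^kH\ra\Big|\le2^{-r},\qquad\Big\|F-\frac c8v^*\Big\|_*\le2^{-r}.\label{approx}
\end{gather}

\emph{Step 2: a special history.} Let $\kappa=2/\max\{p,q\}$ and $\rho_k(m)=m^{k+2}2^{-\kappa m}$. Choose $\nu_0\ge\max\{16,d+1\}$ so large that $\rho_{-1},\dots,\rho_{d-1}$ decrease on $[\nu_0,\infty)$ and
\begin{equation}\label{start}
2^{-\nu_0}+2\rho_{d-1}(\nu_0)+6(2/\nu_0)^{1/p}\le2^{-d}.
\end{equation}
Inductively, let $r_j=\sigma(\nu_0,F_1,\nu_1,\dots,F_{j-1},\nu_{j-1})$. Take $\psi_j,v_j,v_j^*,H_j,F_j$ from Step 1 for the label $r_j$, supported after $\nu_{j-1}$. Then choose $\nu_j\ge4\nu_{j-1}$ so that all of them are supported in $J_j=(\nu_{j-1},\nu_j]$. The $r_j$ are distinct and $r_j>\nu_{j-1}$.

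Let $(\mu_j)_{j\le l}$ be given by Fact~\ref{averages}. From now on $j\le l$. The history $(\nu_0,F_1,\dots,F_l,\nu_l)$ is special. The vectors
$$w=\sum_j\mu_j^{1/p}v_j,\qquad w^*=\sum_j\mu_j^{1/q}v_j^*$$
have the form required in \eqref{goal}, with a common $t$. By (K3), $\|\sum\mu_j^{1/q}F_j\|_*\le2$. So \eqref{approx} gives $\|w^*\|_*\le24/c$.

\emph{Step 3: the norm of $w$.} We need the following.

\begin{claim}
Let $-1\le k<d$, $0\ne a\in K$ and $m=\min\supp a>\nu_0$. There is $G\in\ms_{k+1}$ with $\min G=m$ and
$$\sum_{j:\,J_j\cap G=\emptyset}\mu_j^{1/p}|\la a,z^kH_j\ra|\le\rho_k(m).$$
\end{claim}

Since $m\in G$, only indices with $\nu_{j-1}\ge m$ contribute to this sum, and they satisfy $r_j>m$. We use induction on $k$. For $k=-1$ take $G=\{m\}$. By \eqref{vanish} the sum is at most $\sum_{r>m}2^{-r}\le\rho_{-1}(m)$.

Let $k\ge0$. If $a$ comes from (K1), take $G=\{m\}$; the sum is zero.

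Suppose $a=z\sum_{s\le N}a_s$ comes from (K2). Then $N\le m$. Restrict all $a_s$ to $[m,\infty)$, which does not change $a$, and apply the case $k-1$ to the non-zero ones. At least one of them starts at $m$. By (S1), the union $G$ of the resulting sets is in $\ms_{k+1}$. The sum is at most $m\rho_{k-1}(m)=\rho_k(m)$.

Suppose $a=z\sum_s\gamma_sEa_s$ comes from (K3). If the label of $a_s$ is some $r_j$, then by injectivity of $\sigma$ we have $s=j$, and the preceding terms are $F_1,\dots,F_{j-1}$. Hence there is at most one $s$ such that $a_s$ has a label $r_j$ but $a_s\ne F_j$. Among the non-zero summands $\gamma_sEa_s$ set aside this one, the first one and the last one. They belong to $K$, so we can apply the case $k-1$ to them. Let $G$ be the union of the resulting sets. Then $G\in\ms_{k+1}$, $\min G=m$, and these summands contribute at most $3\rho_{k-1}(m)$.

All remaining non-zero summands satisfy $Ea_s=a_s$ and have labels greater than $m$. One with a label $r_j$ equals $\gamma_sF_j$. By \eqref{vanish}, such summands contribute at most $\sum_{r>m}2^{-r}=2^{-m}$ in total. Let $A$ be the set of indices of the others, and let $\varphi_s$ be as in the definition of a special history. Then
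$$\Phi=\sum_{s\in A}|\gamma_s|^{q/2}\varphi_s,\qquad\Psi=\sum_{j:\,\nu_{j-1}\ge m}\mu_j^{1/2}\psi_j$$
are chain vectors with no common label, and all their labels exceed $m$. By \eqref{profiles}, H\"older's inequality and Proposition~\ref{labels}(1), the summands from $A$ contribute at most
$$6\la\Phi^{2/q},\Psi^{2/p}\ra\le6\la\Phi,\Psi\ra^\kappa\le12\cdot2^{-\kappa m}.$$
For the first inequality, when $p\le q$, write $\Phi^{2/q}\Psi^{2/p}=(\Phi\Psi)^\kappa(\Psi^2)^{1-\kappa}$; the other case is symmetric. Altogether the sum is at most $16\rho_{k-1}(m)\le\rho_k(m)$. The Claim is proved.

To estimate $a(w)$ for $a\in K$, we may assume that $a$ is non-zero and supported after $\nu_0$. Put $\bar H=\sum\mu_j^{1/p}H_j$, so that $\|\bar H\|_p\le3$. For $0\le k<d$ take $G$ from the Claim. As $\ms_d$ is hereditary and spreading, $\{\nu_j:J_j\cap G\ne\emptyset\}\in\ms_d$. By Fact~\ref{averages}, the corresponding part of $\bar H$ has $\ell_p$-norm at most $3(2/\nu_0)^{1/p}$. Hence
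$$|\la a,z^k\bar H\ra|\le\rho_{d-1}(\nu_0)+3(2/\nu_0)^{1/p},\qquad0\le k<d.$$
For $k\ge d$ we use $|\la a,z^k\bar H\ra|\le3$. By \eqref{approx} and \eqref{start},
$$|a(w)|\le2^{-\nu_0}+\sum_{k\ge0}2^{-k}|\la a,z^k\bar H\ra|\le2^{-d}+6\cdot2^{-d}.$$
This proves \eqref{goal}.
\end{proof}

\begin{theorem}\label{main}
Let $1<p<\infty$. The real or complex space $X_p$ is superreflexive and asymptotic $\ell_p$. If $Y,Z$ are subspaces of $X_p$ and $Q:X_p\to X_p/Z$ is the quotient map, then for every operator $T:Y\to X_p/Z$ there is a scalar $\lambda$ such that $T-\lambda Q|_Y$ is compact.
\end{theorem}

\begin{proof}
The first assertion is contained in Proposition~\ref{geometry}. Identify $(X_p/Z)^*$ with $Z^\perp$. Let $\Lambda\subset\K^2$ be the set of all limits
$$\lim_n\big(y_n^*(y_n),\,y_n^*(Ty_n)\big),$$
where $(y_n)\subset Y$ and $(y_n^*)\subset Z^\perp$ are weakly null. This is a linear subspace. Indeed, to add two of its points, pass to a subsequence of the second pair of sequences so that all cross terms tend to zero, and add the sequences.

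Suppose $(0,1)\in\Lambda$. By weak nullness we can pass to a subsequence with $|y_n^*(Ty_n)-1|\le1/4$ for all $n$ and $\sum_{n\ne m}|y_n^*(Ty_m)|\le1/4$. Then for every finitely supported probability vector $t$,
$$\frac12\le\Big|\Big(\sum t_n^{1/q}y_n^*\Big)\Big(T\sum t_n^{1/p}y_n\Big)\Big|\le\|T\|\,\Big\|\sum t_n^{1/p}y_n\Big\|\,\Big\|\sum t_n^{1/q}y_n^*\Big\|_*.$$
This contradicts Proposition~\ref{key}. Hence $\Lambda\subset\{(s,\lambda s):s\in\K\}$ for some $\lambda$.

Suppose $U=T-\lambda Q|_Y$ is not compact. By reflexivity there is a weakly null $(y_n)\subset Y$ with $\|Uy_n\|\to\delta>0$. Choose norming functionals for $Uy_n$ in $Z^\perp$, pass to a weakly convergent subsequence and subtract its limit. We obtain a weakly null $(y_n^*)\subset Z^\perp$ with $y_n^*(Ty_n)-\lambda y_n^*(y_n)\to\delta$. A further subsequence gives a point of $\Lambda$ that contradicts the choice of $\lambda$.
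\end{proof}

\begin{corollary}\label{subquot}
Every infinite dimensional subspace of a quotient of $X_p$, or of $X_p^*$, has the scalar-plus-compact property and is HI.
\end{corollary}

\begin{proof}
Let $Z\subset Y\subset X_p$ and let $U$ be an operator on $Y/Z$. By Theorem~\ref{main}, $(U-\lambda I)Q|_Y$ is compact for some $\lambda$. As $Q$ maps $Y$ onto $Y/Z$, the operator $U-\lambda I$ is compact. Subspaces of quotients of $X_p^*$ are the duals of these reflexive spaces, so they have the same property. Both classes are closed under taking subspaces, and a projection of the form scalar plus compact has finite rank or finite corank.
\end{proof}

Recall \cite{Pi} that $X$ is a \emph{weak Hilbert space} if there are $\delta,C>0$ such that every finite dimensional $V\subset X$ has a subspace of dimension at least $\delta\dim V$ which is $C$-isomorphic to a Hilbert space and $C$-complemented in $X$.

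\begin{corollary}\label{weakH}
Let $1\le\omega_n\to\infty$. Over either scalar field there is a weak Hilbert space $X$ with a basis such that every $n$-dimensional subspace of $X$ is $16\omega_n$-isomorphic to $\ell_2^n$, and every infinite dimensional subspace of a quotient of $X$ is HI and has the scalar-plus-compact property.
\end{corollary}

\begin{proof}
Let $j(n)=\lfloor\min\{n/2,\omega_n\}\rfloor$. As $j(n)\to\infty$, there are $m_1<m_2<\dots$ with $m_{j(n)+1}\ge81^n$ for all $n$. Put $X=[e_{m_j}:j\in\N]\subset X_2$. Corollary~\ref{subquot} applies to the subspaces of quotients of $X$.

Let $V\subset X$ have dimension $n$, and let $P$ be the projection onto the first $j(n)$ basis vectors of $X$. The space $V\cap\ker P$ has dimension at least $n/2$. By Proposition~\ref{geometry} it is $8$-isomorphic to a Hilbert space and $8$-complemented. So $X$ is a weak Hilbert space.

Finally, $V\subset PV\oplus(I-P)V$, and both projections are contractive. The first summand, if non-zero, is $\sqrt{j(n)}$-isomorphic to a Hilbert space by John's theorem. The second is $8$-isomorphic to a Hilbert space. So $d(V,\ell_2^n)\le2\max\{8,\sqrt{j(n)}\}\le16\omega_n$.
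\end{proof}

\begin{remark}
Corollary~\ref{cor-as} includes $p=1$, while Theorem~\ref{main} does not. An asymptotic $\ell_1$ space is never superreflexive, so the range of $p$ in Theorem~\ref{main} cannot be extended to $p=1$ as the theorem stands. We do not know whether some asymptotic $\ell_1$ space has the scalar-plus-compact property in all its infinite dimensional subspaces.
\end{remark}

\end{document}
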